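\documentclass[11pt,a4paper]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\veps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Prob}{Prob}
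\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Semidefinite programming without the square root of the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The number of iterations of a semidefinite programming solver is observed to depend very little on the matrix size $n$, while the bounds for interior-point methods grow like $\sqrt n$. We prove that for Gaussian programs the dependence on $n$ can be removed entirely. We consider programs with an arbitrary well-conditioned strictly feasible pair and a number of constraints proportional to the number of variables. Outside an exponentially small set of inputs: (1)~the optimality equations have a condition number that is bounded independently of $n$; (2)~the primal-dual hybrid gradient method solves the program to accuracy $\veps$ in time $O(\log(1/\veps))$ times the size of the input; (3)~the primal-dual interior-point method, started at the identity, reaches accuracy $\veps$ in $O(\log(1/\veps))$ full Newton steps.
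\end{abstract}

\section{Introduction}

Iteration bounds for interior-point methods are a product of two factors. One is the logarithm of an accuracy or of a condition number. The other is the square root of the barrier parameter, which for semidefinite programs with $n\times n$ matrices is $\sqrt n$. Solvers show little trace of the second factor: a few dozen iterations usually suffice, whatever the size of the problem.

This discrepancy was one of the motivations of Amelunxen and Lotz~\cite{AL} for introducing \emph{weak average-case analysis}, in which an exponentially unlikely set of inputs is set aside before averaging. They showed that Renegar's condition number for conic feasibility is then bounded by a constant. That settles the logarithmic factor and leaves the square root. In this article we remove the square root, for the optimisation problem and for a standard algorithm.

Let $V$ be the space of real symmetric $n\times n$ matrices, of dimension $N=n(n+1)/2$. We use the inner product $\ip XY=\frac1n\tr(X^TY)$ and its norm $\|\cdot\|$, so that $\|I\|=1$, and we write $\|\cdot\|_\infty$ for the spectral norm. For a linear map $\cA\colon V\to\R^m$, $(\cA X)_i=\ip{A_i}X$, consider the programs
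\begin{align}
 &\text{minimise } \ip CX &&\text{subject to }\ \cA X=b,\quad X\succeq0, \tag{P}\\
 &\text{maximise } b^Ty &&\text{subject to }\ \cA^*y+S=C,\quad S\succeq0. \tag{D}
\end{align}
Our random model is the semidefinite version of Todd's model for linear programming~\cite{Todd91}.

\begin{definition}
Fix $0<\alpha<1/2$ and $\kappa\ge1$, and let $\alpha N\le m\le(1-\alpha)N$. Let $\hat X,\hat S\in V$ and $\hat y\in\R^m$ be arbitrary subject to $I\preceq\hat X,\hat S\preceq\kappa I$ and $\|\hat y\|\le\kappa$. A \emph{Gaussian program} is obtained by drawing $A_1,\dots,A_m$ independently from the centred Gaussian distribution on $V$ with covariance $\frac1N\mathrm{id}$, and setting
\[ b=\cA\hat X,\qquad C=\hat S+\cA^*\hat y. \]
\end{definition}

The algorithms see only $(\cA,b,C)$. The hidden triple makes (P) and (D) strictly feasible, and the lower bound $I$ is a normalisation of $b$ and $C$. No solution is planted: the optimal triple $(X^*,y^*,S^*)$ is a nonlinear function of $\cA$.

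Throughout, $c$ and $K$ are positive constants that depend only on $\alpha$ and $\kappa$ and need not be the same at each occurrence. The constants $K_\rho$ also depend on $\rho$, and $n$ is assumed to exceed some $n_0(\alpha,\kappa)$. We obtain bounds independent of $n$ for three quantities:
\begin{enumerate}
\item the condition number of the optimality equations;
\item the rate of convergence of a first-order method;
\item the number of Newton steps of an interior-point method.
\end{enumerate}
The bounds hold for every input outside an exponentially small set, and hence also in weak expectation.

\subsection{The condition of the optimality equations}

Put $L=\ker\cA$. Call $(X,S)$ \emph{complementary} if $X,S\succeq0$ and $XS=0$. The optimal pairs are the complementary pairs with $X\in\hat X+L$ and $S\in\hat S+L^\perp$. If the optimal pair is unique, we compare errors with residuals by means of
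\[
 \mathcal C_\rho=\sup\frac{\|X-X^*\|+\|S-S^*\|}{\dist(X,\hat X+L)+\dist(S,\hat S+L^\perp)},
\]
where the supremum is over complementary pairs $(X,S)\ne(X^*,S^*)$ with $\|X\|,\|S\|\le\rho$. Otherwise $\mathcal C_\rho=\infty$.

\begin{thm}\label{thm:cond}
With probability at least $1-e^{-cn^2}$, a Gaussian program has a unique optimal pair, this pair satisfies $\|X^*\|,\|S^*\|\le K$, and $\mathcal C_\rho\le K_\rho$ for all $\rho>0$.
\end{thm}

The mechanism behind this has no counterpart in linear programming, where the solution is determined by a square basis matrix. In a generic semidefinite program the rank $k$ of $X^*$ satisfies Pataki's inequalities $\binom{k+1}2\le m$ and $\binom{n-k+1}2\le N-m$, see~\cite{Pat,AHO97}. We show that both hold with a margin proportional to $N$. The linear systems that determine the solution are therefore rectangular, and rectangular Gaussian matrices are well conditioned. The difficulty is that these systems are selected by the solution, which depends on $\cA$.

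\subsection{First-order methods}

Write $Z_+$ for the projection of $Z$ onto the positive semidefinite cone. The primal-dual hybrid gradient method~\cite{ChP} with step size $1/4$ starts from $(X_0,y_0)=(0,0)$ and iterates
\begin{equation}\label{eq:pdhg}
 X_{k+1}=\big(X_k-\tfrac14(C-\cA^*y_k)\big)_+,\qquad
 y_{k+1}=y_k+\tfrac14\big(b-\cA(2X_{k+1}-X_k)\big).
\end{equation}

\begin{thm}\label{thm:pdhg}
With probability at least $1-e^{-cn^2}$, the iterates~\eqref{eq:pdhg} for a Gaussian program satisfy
\[ \|X_k-X^*\|+\|y_k-y^*\|\le Ke^{-ck}\qquad\text{for all }k\ge0. \]
\end{thm}

The input consists of $\Theta(n^4)$ numbers. An iteration applies $\cA$ and $\cA^*$ once each and diagonalises one $n\times n$ matrix. With the customary count of $O(n^3)$ operations for the diagonalisation, accuracy $\veps$ is reached in $O(n^4\log(1/\veps))$ operations. In this sense Gaussian programs are solved in weak \emph{linear} time.

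\subsection{Interior-point methods}

For $0<\mu\le1$ consider the equations of the infeasible central path,
\begin{equation}\label{eq:path}
 \cA X=\mu\cA I+(1-\mu)b,\qquad \cA^*y+S=\mu I+(1-\mu)C,\qquad XS+SX=2\mu I.
\end{equation}
For $\mu=1$ they are solved by $(X_0,y_0,S_0)=(I,0,I)$. Given $\theta\in(0,1)$, put $\mu_k=(1-\theta)^k$, and obtain $(X_k,y_k,S_k)$ from its predecessor by one undamped Newton step for~\eqref{eq:path} with $\mu=\mu_k$. This is the path-following method with the direction of Alizadeh, Haeberly and Overton~\cite{AHO98}. Worst-case analyses of such methods take $\theta$ of order $n^{-1/2}$ from a feasible start~\cite{Mon}, and of order $n^{-1}$ from an infeasible one~\cite{Man}. Our main result is that a constant will do.

\begin{thm}\label{thm:ipm}
There is $\theta=\theta(\alpha,\kappa)>0$ such that, with probability at least $1-e^{-n}$, the following holds for a Gaussian program and all $k\ge1$. The $k$-th Newton system is nonsingular, $X_k$ and $S_k$ are positive definite, and
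\[
 \|X_kS_k+S_kX_k-2\mu_kI\|_\infty\le\theta\mu_k,\qquad
 \|X_k-X^*\|_\infty+\|S_k-S^*\|_\infty\le K\sqrt{\mu_k}.
\]
In particular, the infeasibility, the gap $\ip{X_k}{S_k}$ and the distance to the solution fall below $\veps$ after $O(\log(1/\veps))$ Newton steps, uniformly in $n$.
\end{thm}

The worst-case factor $\sqrt n$ arises when the spectral norm of a Newton step is estimated by its Frobenius norm. A random matrix has a much smaller spectral norm, but after the first iteration the step is no longer the projection of a fixed matrix onto a random subspace. We deal with this by conditioning on a nearby point of the central path, which leaves $L$ almost uniformly distributed on a slightly smaller Grassmannian. By a strong form of Theorem~\ref{thm:cond}, the step is a Lipschitz function there, so it is close to its mean in the spectral norm. The mean is controlled by integration by parts.

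\begin{remark}
We do not estimate the constants, and the proofs would give poor values. The results account for the independence of the dimension, and not for the actual number of iterations seen in practice. They do not cover sparse or structured data, or the regime $m=o(n^2)$.
\end{remark}

\subsection{Relation to previous work}

The bound $O(\sqrt n\log(1/\veps))$ goes back to Nesterov and Nemirovskii~\cite{NN}. The probabilistic analyses~\cite{Ye,AJPY,DST} for linear programming and~\cite{AB2,AL} for general cones control the logarithmic factor and keep a power of the dimension. The idea that Newton steps should be spread out, and that this should permit long steps, is due to Mizuno, Todd and Ye~\cite{MTY}. Their ``anticipated'' bounds for linear programming are heuristic, since they treat the subspace as freshly random in each iteration. We know of no earlier bound of order $o(\sqrt n)$ for an interior-point method on random semidefinite programs.

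Generic programs are nondegenerate and strictly complementary~\cite{AHO97}. Under such hypotheses the optimality equations are locally well posed~\cite{NO,CS} and first-order methods eventually converge linearly~\cite{KJY,Jiang}, with neighbourhoods and rates that depend on the instance. For random linear programs, Xiong~\cite{Xiong} bounds the iteration count of a restarted version of~\eqref{eq:pdhg} by a polynomial in the dimension. Dimension-free linear rates are known in compressive sensing~\cite{ORS}, where the solution is planted and so is independent of the measurements. Amelunxen and B\"urgisser~\cite{AB1} found the exact distribution of the rank of the solution in a fully Gaussian model.

Our use of the coarea formula follows a standard technique in the theory of condition~\cite{BC}, and Proposition~\ref{prop:compare}(b) is a relative of the concentration of conic intrinsic volumes~\cite{ALMT}. Combining concentration with a net is Milman's method from the proof of Dvoretzky's theorem. Integration by parts is a classical tool of random matrix theory, and the memory terms in Lemma~\ref{le:deloc} resemble the Onsager terms of approximate message passing~\cite{BM}.

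\subsection{Organisation of paper}

Section~\ref{sec:path} determines the distribution of a point on the central path and compares it with that of a Gaussian matrix. Section~\ref{sec:cond} derives the margin in Pataki's inequalities and proves Theorem~\ref{thm:cond}, in a form that is uniform along the path. Theorem~\ref{thm:pdhg} follows in Section~\ref{sec:pdhg}, and Theorem~\ref{thm:ipm} is proved in Section~\ref{sec:ipm}.

\section{The central path of a Gaussian program}\label{sec:path}

The subspace $L$ is uniformly distributed on the Grassmannian $\Gr$ of subspaces of $V$ of dimension $d=N-m$. We identify tangent vectors at $L$ with maps $B\colon L\to L^\perp$ and give them the Hilbert--Schmidt norm. Let $P$ and $P^\perp$ be the orthogonal projections onto $L$ and $L^\perp$, and let $R=P-P^\perp$. For operators on $V$, $\|\cdot\|$ is the operator norm. For matrices we have $\|Y\|\le\|Y\|_\infty\le\sqrt n\,\|Y\|$.

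For $\mu\ge0$ let $\phi_\mu(z)=\frac12(z+\sqrt{z^2+4\mu})$ be the usual smoothing of the positive part. Then
\[ \phi_\mu(z)-\phi_\mu(-z)=z,\qquad \phi_\mu(z)\phi_\mu(-z)=\mu,\qquad z_+\le\phi_\mu(z)\le z_++\sqrt\mu. \]
The pairs $X,S\succeq0$ with $XS=\mu I$ are thus parametrised by $Z=X-S$, via $X=\phi_\mu(Z)$ and $S=\phi_\mu(-Z)$. For $0\le\mu\le1$ put $\hat X_\mu=\mu I+(1-\mu)\hat X$, $\hat S_\mu=\mu I+(1-\mu)\hat S$, and
\[
 x=\phi_\mu(Z)-\hat X_\mu,\qquad s=\phi_\mu(-Z)-\hat S_\mu,\qquad F_\mu(Z)=P^\perp x-Ps.
\]
By strict feasibility~\cite{Todd01}, $F_\mu$ has exactly one zero $Z(\mu)$ for $\mu>0$, which gives the positive definite solution of~\eqref{eq:path}. The zeros of $F_0$ exist and correspond to the optimal pairs. We write $X(\mu)$, $S(\mu)$, $x(\mu)$, $s(\mu)$ for the matrices belonging to $Z(\mu)$.

If $Z$ and $Z'$ have eigenpairs $(z_i,v_i)$ and $(z_j',v_j')$, then for any function $f$
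\begin{equation}\label{eq:divdiff}
 v_i^T\big(f(Z)-f(Z')\big)v_j'=\frac{f(z_i)-f(z_j')}{z_i-z_j'}\;v_i^T(Z-Z')v_j',
\end{equation}
both sides being read as zero if $z_i=z_j'$. In particular, a scalar Lipschitz function acts on $(V,\|\cdot\|)$ with the same Lipschitz constant. The difference quotients of $\phi_\mu$ lie in $[0,1]$ and equal
\begin{equation}\label{eq:D}
 D(z,z')=\frac{\phi_\mu(z)}{\phi_\mu(z)+\phi_\mu(-z')}
\end{equation}
whenever the denominator is nonzero. For $\mu>0$, the derivative $D$ of $\phi_\mu$ at $Z$ is a self-adjoint operator on $V$ with eigenvalues $D(z_i,z_j)\in(0,1)$, $i\le j$. The derivative of $F_\mu$ is
\[ J=P^\perp D+P(1-D). \]
List the eigenvalues of $D$ as $D_1,\dots,D_N$, and let $p_\Sigma$, $|\Sigma|=d$, be the Pl\"ucker coordinates of $L$ in an orthonormal eigenbasis, normalised by $\sum p_\Sigma^2=1$. Laplace expansion gives
\begin{equation}\label{eq:det}
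 \det J=\sum_{|\Sigma|=d}p_\Sigma^2\prod_{l\in\Sigma}(1-D_l)\prod_{l\notin\Sigma}D_l\in(0,1].
\end{equation}
Moreover $1-2J=R(2D-1)$ has norm at most $1$, which means that $\ip Y{J^{-1}Y}\ge\|Y\|^2$ for all $Y$. Hence
\begin{equation}\label{eq:traces}
 \tr(J^{-1}P^\perp)\ge m,\qquad \tr(J^{-1}P)\ge d.
\end{equation}

\subsection{Avoiding matrices of low rank}

For a subspace $E\subseteq V$ let
\[ \cS(E,\delta,B)=\{Y+Y'\mid Y\in E,\ Y'\in V,\ \rank Y'\le\delta n,\ \|Y\|,\|Y'\|\le B\}, \]
and let $\sep(L,\cS)$ be the distance from the unit sphere of $L$ to a set $\cS$.

\begin{lemma}\label{le:avoid}
For $0<\gamma<1$ and $B\ge1$ there is $\veps\in(0,1)$ such that the following holds for large $n$. Let $L'$ be a uniformly random subspace of codimension $\ell$ in a subspace $H\subseteq V$, and let $\dim E\le\ell-\gamma N$. Then
\[ \Prob\{\sep(L',\cS(E,\gamma/10,B))\le\veps\}\le4^{-N}. \]
\end{lemma}

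\begin{proof}
The $n\times n$ matrices of unit norm and rank at most $k$ have an $\veps$-net of size $(9/\veps)^{(2n+1)k}$, see~\cite[Lemma 3.1]{CP}. Since $(2n+1)\gamma n/10+1\le\gamma N/2$, our set is covered by $(KB/\veps)^{\ell-\gamma N/2}$ balls of radius $\veps$. Project their centres onto $H$. If the event occurs and $\veps\le1/4$, then a nonzero projected centre, after normalisation, is within $4\veps$ of $L'$. For a fixed unit vector of $H$ this has probability at most $e^{N/2}(4\veps)^\ell$, see~\cite[Lemma 2.2]{DG}. The union bound gives $(KB)^N\veps^{\gamma N/2}$, which is at most $4^{-N}$ for small $\veps$.
\end{proof}

Let $\delta_0=\alpha/20$, and let $\veps_0$ be given by Lemma~\ref{le:avoid} for $\gamma=\alpha/2$ and $B=5\kappa$. With probability at least $1-2\cdot4^{-N}$,
\begin{equation}\label{eq:spread}
 \sep(L,\cS(0,\delta_0,4))>\veps_0,\qquad \sep(L^\perp,\cS(0,\delta_0,4))>\veps_0.
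\end{equation}
We call $L$ \emph{spread} if~\eqref{eq:spread} holds with $\veps_0/2$ in place of $\veps_0$.

\begin{lemma}\label{le:apriori}
\textup{(a)} If $L$ is spread, then $\|Z\|,\|x\|,\|s\|\le K$ at every zero of every $F_\mu$, $0\le\mu\le1$.

\textup{(b)} For each $\mu\in(0,1)$ we have $\|x(\mu)\|,\|s(\mu)\|\ge c(1-\mu)$ with probability at least $1-2\cdot4^{-N}$.
\end{lemma}

\begin{proof}
At a zero we have $\ip xs=0$, and so
\[ \ip XI+\ip SI\le\ip X{\hat S_\mu}+\ip S{\hat X_\mu}=\mu+\ip{\hat X_\mu}{\hat S_\mu}\le1+\kappa^2. \]
Thus $X$ and $S$ each have at most $\delta_0n/2$ eigenvalues above $M=2(1+\kappa^2)/\delta_0$. In particular $x\in L$ is within $M+\kappa$ of a matrix of rank at most $\delta_0n$. If $L$ is spread, this forces $\|x\|\le2(M+\kappa)/\veps_0$. The same holds for $s$, and (a) follows.

For (b) let $Y=\hat S_\mu-\mu\hat X_\mu^{-1}$. This matrix is not random, and
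\[ (1-\mu)I\preceq Y\preceq2\kappa(1-\mu)I,\qquad s+Y=-Sx\hat X_\mu^{-1}. \]
Let $\Pi$ be the spectral projector of $S$ for $[0,M]$. Then $\|\Pi(s+Y)\Pi\|\le M\|x\|$, and $s+Y-\Pi(s+Y)\Pi$ has rank at most $\delta_0n$. Suppose that $M\|x\|\le\veps_0(1-\mu)/4$. Then $\|s\|\ge\|\Pi Y\Pi\|-M\|x\|\ge(1-\mu)/2$, and the unit vector $s/\|s\|\in L^\perp$ is within $\veps_0$ of $\cS(\R Y,\delta_0,5\kappa)$. This has probability at most $4^{-N}$. The bound for $\|s\|$ is symmetric.
\end{proof}

\subsection{The distribution of a central point}

Fix $\mu>0$ and regard $x$, $s$ and $h=\ip xs$ as functions of $Z$. Let
\[ \cH=\{Z\mid h=0,\ x\ne0,\ s\ne0\},\qquad \Gr_Z=\{L\mid x\in L,\ s\in L^\perp\}\quad(Z\in\cH). \]
The \emph{fibre} $\Gr_Z$ consists of the $L$ with $Z(\mu)=Z$. It is isometric to the Grassmannian of $(d-1)$-dimensional subspaces of $\{x,s\}^\perp$. We write $\E_Z$ and $\Prob_Z$ for its uniform distribution, and $O_l$ for the volume of the unit sphere in $\R^l$.

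\begin{lemma}\label{le:coarea}
For every event $\cE\subseteq\Gr$,
\[
 \Prob\{L\in\cE,\ Z(\mu)\in\cH\}=\frac{O_dO_m}{O_NO_{N-1}}\int_\cH\frac{\E_Z[1_\cE\det J]}{\|x\|^{m-1}\|s\|^{d-1}}\,\frac{dZ}{\|\nabla h\|},
\]
where $dZ$ is surface measure. In particular, given $Z(\mu)=Z\in\cH$, the subspace $L$ has a density on $\Gr_Z$ proportional to $\det J$. The same holds for any $\mu>0$ and any positive definite matrices in place of $\hat X_\mu,\hat S_\mu$.
\end{lemma}

\begin{proof}
For $L\in\Gr_Z$ we have $\nabla h=Ds-(1-D)x=-J^*(x-s)\ne0$, so $\cH$ is a smooth hypersurface. A tangent vector $B$ changes $P$ by $B+B^*$. The derivative of $L\mapsto Z(\mu)$ is therefore $B\mapsto J^{-1}(Bx+B^*s)$. The map $B\mapsto Bx+B^*s$ has image $(x-s)^\perp$, and its nonzero singular values are $\|x\|$, $\|s\|$ and $\|x-s\|$, with multiplicities $m-1$, $d-1$ and $1$. On $(x-s)^\perp$ the map $J^{-1}$ multiplies volumes by $\|J^*(x-s)\|/(\|x-s\|\det J)$. So the normal Jacobian is $\|x\|^{m-1}\|s\|^{d-1}\|\nabla h\|/\det J$. Now apply the coarea formula. The constant is the ratio of the volumes of $\Gr_Z$ and $\Gr$.
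\end{proof}

\begin{proposition}\label{prop:compare}
There is a constant $\bar\mu>0$ such that the following holds for $0<\mu\le\bar\mu$ and $\sqrt\mu\le\eta\le1$. Let $z_1,\dots,z_n$ be the eigenvalues of $Z(\mu)$, and let $n_\circ$ be the number of those in $[-\eta,\eta]$.
\begin{enumerate}
\item[\textup{(a)}] $\Prob\{n_\circ>K\eta n\}\le N^Ke^{-c\eta^4N}$ and $\Prob\{n_\circ\ge1\}\le N^K(\eta+4^{-N})$.
\item[\textup{(b)}] With probability at least $1-N^Ke^{-c\eta^2N}$ there is $\tau\in[c,K]$ with
\[ \bigg|\sum_{i\le j}\frac{\phi_\mu(z_i)}{\phi_\mu(z_i)+\tau\phi_\mu(-z_j)}-m\bigg|\le\eta N. \]
\item[\textup{(c)}] If $\Prob_Z(\cE)\le2\cdot4^{-N}$ for all $Z\in\cH$, then $\Prob(\cE)\le N^K2^{-N}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\bar\mu\le1/2$. By Lemma~\ref{le:apriori}, apart from an event of probability $4\cdot4^{-N}$, the space $\Gr$ is covered by $KN^2$ cells
\[ a\|x\|\sqrt{N/m}\in[1,1+1/N],\qquad a'\|s\|\sqrt{N/d}\in[1,1+1/N], \]
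with $a,a'\in[c,K]$. It suffices to treat one cell. The matrix $W=aX(\mu)-a'S(\mu)$ is the central point for the data $(a\hat X_\mu,a'\hat S_\mu)$ and the parameter $\nu=aa'\mu$. We apply Lemma~\ref{le:coarea} to these data, and let $h$, $\cH$, $D$ and $J$ refer to them. The fibres are unchanged, and by~\eqref{eq:D} the sum in (b) with $\tau=a'/a$ is $\tr D$.

Let $\cB\subseteq\cH$ be a set of values of $W$ in the cell. By Stirling's formula, $O_l$ equals $(2\pi e/l)^{l/2}$ and $\binom{N-2}{d-1}$ equals $N^Nd^{-d}m^{-m}$ up to factors between $N^{-K}$ and $N^K$. Hence
\[
 \Prob\{L\in\cE,\ W\in\cB\}\le N^K\,q\,\Big(\frac N{2\pi e}\Big)^{N/2}\int_\cB\frac{dW}{\|\nabla h\|},\qquad
 q=\binom{N-2}{d-1}\sup_{W\in\cB}\E_W[1_\cE\det J].
\]

To bound the integral we thicken $\cB$ radially. We have $h=\nu+aa'\ip{\hat X_\mu}{\hat S_\mu}-g$, where
\[ g(W)=a'\ip{\phi_\nu(W)}{\hat S_\mu}+a\ip{\phi_\nu(-W)}{\hat X_\mu}. \]
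Since $w\phi_\nu'(w)\ge\phi_\nu(w)-\sqrt\nu$, at every zero of $h$
\[ -\ip{\nabla h}W\ge g(W)-(a+a')\kappa\sqrt\nu\ge aa'-(a+a')\kappa\sqrt\nu\ge c, \]
provided $\bar\mu$ is small. So each ray from the origin meets $\cH$ at most once, and the set $[1,1+1/N]\cdot\cB$ has volume at least $\frac cN\int_\cB dW/\|\nabla h\|$. Put $\hat W=a\hat X_\mu-a'\hat S_\mu$. In the cell we have $\|W-\hat W\|=\|ax-a's\|\le1+1/N$, so the thickened set lies within $1+K/N$ of $\hat W$. Let $G$ be distributed like $A_1$. On that ball the density of $\hat W+G$ is at least $c(N/2\pi e)^{N/2}$. Therefore
\begin{equation}\label{eq:compare}
 \Prob\{L\in\cE,\ W\in\cB\}\le N^K\,q\,\Prob\{\hat W+G\in[1,2]\cdot\cB\}.
\end{equation}

As $\det J\le1$, we have $q\le2^N\sup_W\Prob_W(\cE)$, which proves (c).

On a fibre, the Pl\"ucker vector of $L$ is the exterior product of $x/\|x\|$ with an isotropic unit vector in $\bigwedge^{d-1}\{x,s\}^\perp$. Hence $\E_W[p_\Sigma^2]\le\binom{N-2}{d-1}^{-1}$. By~\eqref{eq:det}, $\binom{N-2}{d-1}\E_W[\det J]$ is then at most the probability that independent Bernoulli variables with means $D_1,\dots,D_N$ sum to $m$. Thus $q\le1$ always. If $|\tr D-m|>\eta N$ on $\cB$, then $q\le e^{-2\eta^2N}$ by Hoeffding's inequality. This proves (b).

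For (a), each $|z_i|\le\eta$ gives an eigenvalue of $tW$, $1\le t\le2$, of modulus at most $\eta'=K\eta$, where we take $K\ge1$. By~\cite[Theorem 1]{APSSS}, the expected number of eigenvalues of $\hat W+G$ in an interval is at most $Kn$ times its length, for every $\hat W$. With~\eqref{eq:compare} this gives the second bound. For the first, let $0\le\chi\le1$ be a $1/\eta$-Lipschitz function that equals $1$ on $[-\eta',\eta']$ and vanishes outside $[-2\eta',2\eta']$. Then $\frac1n\tr\chi(\hat W+G)$ has mean at most $K\eta$ and is $1/\eta$-Lipschitz in $G$. By Gaussian concentration it exceeds its mean by $\eta$ with probability at most $e^{-\eta^4N/2}$.
\end{proof}

\section{The condition of the optimality equations}\label{sec:cond}

We prove Theorem~\ref{thm:cond} in the following stronger form.

\begin{proposition}\label{prop:regular}
There are a constant $r>0$ and a set $\cU\subseteq\Gr$ with $\Prob(\cU)\ge1-e^{-cN}$ such that the following holds for all $L$ in the open $r$-neighbourhood $\cU^+$ of $\cU$ and all $\mu\in[0,1]$. The map $F_\mu$ has a unique zero $Z(\mu)$, it satisfies $\|Z(\mu)\|\le K$, and
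\begin{equation}\label{eq:regular}
 \|Z-Z'\|\le K_\rho\,\|F_\mu(Z)-F_\mu(Z')\|
\end{equation}
whenever $\|Z\|\le\rho$ and $\|Z'-Z(\mu)\|\le r$.
\end{proposition}

The first step is deterministic. Given $\bar Z\in V$ and $\eta>0$, let $\Pi_+$ and $\Pi_-$ be the spectral projectors of $\bar Z$ for $(\eta,\infty)$ and $(-\infty,-\eta)$, and put
\[ E_+=\{Y\in V\mid Y\Pi_-=0\},\qquad E_-=\{Y\in V\mid Y\Pi_+=0\}. \]
For $\bar Z=X^*-S^*$ these are slight enlargements of the spans of the faces containing $X^*$ and $S^*$.

\begin{lemma}\label{le:determ}
\textup{(a)} Let $\eta,\delta,\veps\in(0,1)$, and suppose that
\begin{equation}\label{eq:sep}
 \sep(L,\cS(E_+,\delta,4))>\veps,\qquad \sep(L^\perp,\cS(E_-,\delta,4))>\veps.
\end{equation}
Then~\eqref{eq:regular} holds for all $\mu\in[0,1]$, $\|Z\|\le\rho$ and $\|Z'-\bar Z\|\le r_0$. Here $r_0>0$ depends only on $\eta,\delta,\veps$, and the constant in~\eqref{eq:regular} only on these and $\rho$.

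\textup{(b)} If $L$ is spread and $\nu>0$, then~\eqref{eq:regular} holds for all $\mu\in[\nu,1]$ and $\|Z\|,\|Z'\|\le\rho$, with a constant that also depends on $\nu$.
\end{lemma}

\begin{proof}
Let $Z\ne Z'$ and put
\[ \Delta=\frac{Z-Z'}{\|Z-Z'\|},\qquad \xi=\frac{\phi_\mu(Z)-\phi_\mu(Z')}{\|Z-Z'\|},\qquad \zeta=\Delta-\xi. \]
We need a lower bound for $t=\|P^\perp\xi+P\zeta\|$. With $\Delta_{ij}=v_i^T\Delta v_j'$ and the difference quotients $D_{ij}\in[0,1]$ of $\phi_\mu$, equation~\eqref{eq:divdiff} gives $\|\xi\|,\|\zeta\|\le1$ and
\begin{equation}\label{eq:dissip}
 \frac1n\sum_{i,j}D_{ij}(1-D_{ij})\Delta_{ij}^2=\ip\xi\zeta=\ip{P^\perp\xi}\zeta+\ip\xi{P\zeta}\le2t.
\end{equation}
Changing the signs of $Z,Z',\bar Z$ and exchanging $L$ with $L^\perp$ exchanges the roles of $\xi$ and $\zeta$. So we may assume $\|\xi\|\ge1/2$.

Let $\Pi$ be an orthogonal projector of $\R^n$ and $E=\{Y\mid Y\Pi=0\}$. We claim that if $\xi\Pi$ is within $t'$ of a matrix of rank at most $\delta n/4$, and $t,t'\le1/6$, then
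\begin{equation}\label{eq:claim}
 \sep(L,\cS(E,\delta,4))\le3t+6t'.
\end{equation}
Indeed, $Y=(1-\Pi)\xi(1-\Pi)$ lies in $E$. The symmetric matrix $\xi-Y=\xi\Pi+(\xi\Pi)^T(1-\Pi)$ has norm at most $1$ and is within $2t'$ of a symmetric matrix $Y'$ of rank at most $\delta n$. So $P\xi$ is within $t+2t'$ of $Y+Y'$, and dividing by $\|P\xi\|\ge1/3$ gives~\eqref{eq:claim}.

Let $M=\rho\sqrt{8/\delta}$, and let $\Pi_M$ be the spectral projector of $Z$ for $[-M,M]$. Its corank is at most $\delta n/8$.

(a) Put $g(z)=\min\{1,(-z)_+/\eta\}$. If $|z_i|\le M$, then~\eqref{eq:D} shows that $g(z_j')\le M'(1-D_{ij})$ with $M'=1+(M+1)/\eta$. By~\eqref{eq:dissip}, $\|\Pi_M\xi g(Z')\|\le M'\sqrt{2t}$. Next, $\|g(\bar Z)-g(Z')\|\le r_0/\eta$, so this difference is the sum of a matrix of rank at most $\delta n/8$ and a matrix of spectral norm at most $r_0\sqrt{8/\delta}/\eta$. Since $\xi\Pi_-=\xi g(\bar Z)\Pi_-$, the claim applies to $\Pi=\Pi_-$ with
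\[ t'=M'\sqrt{2t}+r_0\sqrt{8/\delta}/\eta. \]
Choose $r_0$ so that the second term is $\veps/12$. For small $t$, \eqref{eq:claim} then contradicts~\eqref{eq:sep}.

(b) Take $\delta=\delta_0$, and define $\Pi_M'$ from $Z'$ in the same way. If $|z_i|,|z_j'|\le M$, then $1-D_{ij}\ge c'$ for some $c'=c'(M,\nu)>0$. By~\eqref{eq:dissip}, $\|\Pi_M\xi\Pi_M'\|\le\sqrt{2t/c'}$. The claim applies to $\Pi=I$ with $t'=\sqrt{2t/c'}$, and for small $t$ it contradicts the assumption that $L$ is spread.
\end{proof}

The second step is the margin in Pataki's inequalities.

\begin{lemma}\label{le:pataki}
There are constants $\gamma\in(0,\alpha)$ and $\eta\in(0,1/2)$, with $\eta^3\le\bar\mu$, such that for each $\mu\in(0,\eta^3]$ the matrix $\bar Z=Z(\mu)$ satisfies, with probability at least $1-e^{-cN}$,
\begin{equation}\label{eq:pataki}
 \|\bar Z\|\le K,\qquad \rank\Pi_\pm\ge\alpha n/4,\qquad \dim E_+\le m-2\gamma N,\qquad \dim E_-\le d-2\gamma N.
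\end{equation}
\end{lemma}

\begin{proof}
The first bound is Lemma~\ref{le:apriori}(a). Consider any small fixed $\eta$ and $\mu\le\eta^3$, and put $n_\pm=\rank\Pi_\pm$. By Proposition~\ref{prop:compare}, with exponentially small failure probability in $N$, we have $n_\circ\le K\eta n$ and the estimate in part (b) holds. Denote its summands by $D_{ij}^\tau$. They are symmetric in $i,j$. They are at least $1-K\eta$ if $z_i,z_j>\eta$, and at most $K\eta$ if $z_i,z_j<-\eta$. Writing $\sum'$ for the sum over pairs with $z_i>\eta$ and $z_j<-\eta$, we get
\begin{equation}\label{eq:count}
 m=\frac{n_+^2}2+{\sum}'D_{ij}^\tau+O(\eta N),\qquad d=\frac{n_-^2}2+{\sum}'(1-D_{ij}^\tau)+O(\eta N),
\end{equation}
with implied constants independent of $\eta$.

We use this for two values of $\eta$. First, \eqref{eq:count} gives $\alpha N\le nn_\pm+K\eta N$. So for a small constant $\eta=\eta_0$ we have $n_\pm\ge\alpha n/4$. As $\|\bar Z\|\le K$, at least $\alpha n/8$ eigenvalues of each sign have modulus in $[\eta_0,K]$. For pairs of these with opposite signs, $D_{ij}^\tau\in[c,1-c]$ for every admissible $\tau$. Hence there is a constant $\gamma\in(0,\alpha)$ such that, for every $\eta\le\eta_0$, both sums in~\eqref{eq:count} are at least $3\gamma N$. Since $\dim E_\pm=n_\pm^2/2+O(\eta N)$, a second, sufficiently small value of $\eta$ gives~\eqref{eq:pataki}.
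\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:regular}]
Take $\gamma,\eta$ from Lemma~\ref{le:pataki} and put $\delta=\gamma/10$. We work at a parameter value $\nu\le\eta^3$ to be chosen below. Until then, no constant depends on $\nu$.

Consider a fibre $\Gr_{\bar Z}$ such that $\bar Z$ satisfies~\eqref{eq:pataki}. On the range of $\Pi_-$ the matrix $\phi_\nu(\bar Z)$ is at most $\nu/\eta\le1/2$, so $\Pi_-x\Pi_-\preceq-\Pi_-/2$. For $Y\in\cS(E_+,\delta,4)$, on the other hand, $\Pi_-Y\Pi_-$ has rank at most $\alpha n/10$, while $\rank\Pi_-\ge\alpha n/4$. It follows that $\pm x/\|x\|$ have distance at least a constant $c_1\in(0,1)$ from $\cS(E_+,\delta,4)$.

A uniform element of the fibre is $L=\R x\oplus L'$, where $L'$ is uniform of codimension $m-1$ in $\{x,s\}^\perp$. Suppose that a unit vector of $L$ is within $\veps\le c_1/2$ of $\cS(E_+,\delta,4)$. Then its component in $L'$ has norm at least $c_1/4$, and so
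\[ \sep\big(L',\cS(E_++\R x,\delta,20/c_1)\big)\le4\veps/c_1. \]
By Lemma~\ref{le:avoid}, this has probability at most $4^{-N}$ for a small constant $\veps$. The same argument applies to $L^\perp$.

Let $\cU$ be the set of $L$ that satisfy~\eqref{eq:spread}, and~\eqref{eq:sep} with $\bar Z=Z(\nu)$. Proposition~\ref{prop:compare}(c) and Lemmas~\ref{le:apriori} and~\ref{le:pataki} now give $\Prob(\cU)\ge1-e^{-cN}$.

Let $r\le\min\{\veps,\veps_0\}/2$, let $L$ be within distance $r$ of some $L_0\in\cU$, and let $\bar Z$ be the point $Z(\nu)$ for $L_0$. Then $L$ is spread and satisfies~\eqref{eq:sep} for this $\bar Z$, with $\veps/2$ in place of $\veps$. By Lemmas~\ref{le:apriori}(a) and~\ref{le:determ}(a), every zero $Z$ of $F_\mu$ with $\mu\le\nu$ satisfies
\[ \|Z-\bar Z\|\le K\|F_\mu(\bar Z)\|\le K(\sqrt\nu+r). \]
Choose $\nu$ and $r\le r_0/2$ so that the right-hand side is at most $r_0/2$. Then Lemma~\ref{le:determ}(a) gives~\eqref{eq:regular}, and with it the uniqueness of the zero, for $\mu\le\nu$. Lemma~\ref{le:determ}(b) covers $\mu\ge\nu$.
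\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cond}]
Apply~\eqref{eq:regular} with $\mu=0$, $Z=X-S$ and $Z'=X^*-S^*$. Both $\|X-X^*\|$ and $\|S-S^*\|$ are at most $\|Z-Z'\|$, and $\|F_0(Z)\|$ is at most the denominator in the definition of $\mathcal C_\rho$.
\end{proof}

\section{First-order methods}\label{sec:pdhg}

The passage from an error bound to linear convergence is standard. We include it to show that no dimension factor is lost.

\begin{proof}[Proof of Theorem~\ref{thm:pdhg}]
With probability at least $1-e^{-cN}$, the conclusion of Theorem~\ref{thm:cond} holds and the $m$ singular values of $\cA$ lie in $[c,2]$, see~\cite[Theorem II.13]{DS}. Then $\|y^*\|\le K$, because $\cA^*(y^*-\hat y)=\hat S-S^*$. On pairs $w=(X,y)$, the quadratic form
\[ |w|^2=\|X\|^2+\|y\|^2+\tfrac12y^T\cA X \]
is within a factor $2$ of the Euclidean one.

Let $w^+=(X^+,y^+)$ be the successor of an iterate $w$, and put $S^+=C-\cA^*y+4(X^+-X)$. By~\eqref{eq:pdhg}, $(X^+,S^+)$ is complementary and
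\begin{equation}\label{eq:resid}
\begin{split}
 C-\cA^*y^+-S^+&=4(X-X^+)+\cA^*(y-y^+),\\
 \cA X^+-b&=4(y-y^+)+\cA(X-X^+).
\end{split}
\end{equation}
Pair these equations with $X^+-X^*$ and $y^+-y^*$ and add. The left-hand sides give $\ip{S^*-S^+}{X^+-X^*}\ge0$. The right-hand sides give four times the inner product of $w-w^+$ and $w^+-w^*$ with respect to $|\cdot|$. Hence
\begin{equation}\label{eq:fejer}
 |w^+-w^*|^2\le|w-w^*|^2-|w^+-w|^2.
\end{equation}
In particular, all iterates and all $S^+$ have norm at most $K$. By~\eqref{eq:resid} and Theorem~\ref{thm:cond},
\[ \|X^+-X^*\|+\|S^+-S^*\|\le K|w^+-w|. \]
Since $\cA^*(y-y^*)=S^*-S^++4(X^+-X)$, it follows that $|w-w^*|\le K|w^+-w|$. Now~\eqref{eq:fejer} gives $|w^+-w^*|^2\le(1-c)|w-w^*|^2$.
\end{proof}

\section{Interior-point methods}\label{sec:ipm}

Proposition~\ref{prop:regular} gives estimates in the norm $\|\cdot\|$. In particular, for $L\in\cU^+$ and $\mu>0$ we have $\|J^{-1}\|\le K$ at all points within $r$ of $Z(\mu)$. Newton's method needs estimates in $\|\cdot\|_\infty$, and we first set up the passage from one to the other.

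\subsection{From stability to spectral norm bounds}

The space $\Gr$ and the fibres $\Gr_Z$ have Ricci curvature at least $N-4$. By the isoperimetric inequality of Bakry and Ledoux~\cite{BL}, passing from a set to its $t$-neighbourhood increases the Gaussian quantile of its uniform measure by at least $t\sqrt{N-4}$. We use two consequences:
\begin{enumerate}
\item[(G1)] a $1$-Lipschitz function deviates from its mean by more than $t$ with probability at most $2e^{-cNt^2}$;
\item[(G2)] the $r$-neighbourhood of a set of measure $p$ has measure at least $\min\{1/2,e^{cN}p\}$.
\end{enumerate}
The second allows us to disregard the weight $\det J$ in Lemma~\ref{le:coarea}.

\begin{lemma}\label{le:transfer}
There is a constant $K_0\ge2$ with the following property. Let $\mu\in(0,1)$, and let $\cE\subseteq\cU$ satisfy $\Prob_Z(\cE)\le e^{-K_0n}$ for all $Z\in\cH$. Then $\Prob\{L\in\cE,\ Z(\mu)\in\cH\}\le e^{-2n}$.
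\end{lemma}

\begin{proof}
Fix a fibre, and let $f=\det J/\E_Z[\det J]$ be the conditional density. Suppose that $L'\in\cU$ and $L$ lie in this fibre at distance less than $r$. They have the same $D$, so $J'-J=(P'-P)(1-2D)$, and
\[ \frac{f(L')}{f(L)}=\det\big(1+J^{-1}(J'-J)\big)\le\exp\big(\|J^{-1}\|_\HS\|J'-J\|_\HS\big)\le e^{K_1n} \]
for a constant $K_1$. For $t\ge t_0=3e^{K_1n}$, the $r$-neighbourhood of $\cU\cap\{f>t\}$ thus lies in $\{f>te^{-K_1n}\}$, a set of measure at most $1/3$. By (G2),
\[ \Prob_Z(\cU\cap\{f>t\})\le e^{-cN}\Prob_Z\{f>te^{-K_1n}\}. \]
Integrating over $t$ gives $\E_Z[1_\cE f]\le t_0\Prob_Z(\cE)+e^{K_1n-cN}$. Take $K_0=K_1+3$.
\end{proof}

In the next lemma, $\cG$ is either $\Gr$, with $H=V$, or a fibre $\Gr_Z$, with $H=\{x,s\}^\perp$. A skew-adjoint operator $\Theta$ on $V$ that vanishes on $H^\perp$ generates a flow $L\mapsto e^{t\Theta}L$, which preserves $\cG$ and its uniform measure. A dot denotes the derivative along this flow.

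\begin{lemma}\label{le:deloc}
Let $\lambda>0$. For $1\le i\le j$, let $u_i,v_i\in V$ and operators $G_i$ on $V$ depend smoothly on $L\in\cG\cap\cU^+$. Suppose that for all $\Theta$ as above
\begin{gather*}
 \|u_i\|+\|v_i\|\le2^{j-i}\lambda,\qquad \|\dot u_i\|+\|\dot v_i\|\le2^{j-i}\lambda\|\Theta\|,\qquad \|G_i\|\le K8^{i-j},\\
 \dot u_j-\dot v_j=\sum_{i\le j}G_i(P^\perp\Theta u_i-P\Theta v_i).
\end{gather*}
Let $p_i$ and $q_i$ be the averages of $\frac1N\tr(G_iP^\perp)$ and $\frac1N\tr(G_iP)$ over $\cG\cap\cU^+$, and put $Y=\sum_i(p_iu_i-q_iv_i)$. Then there is $Y_0\in H^\perp$ with $\|Y_0\|\le K\lambda$ such that
\[ \|Y-Y_0\|_\infty\le K\lambda \]
for all $L\in\cG\cap\cU$ outside a set of uniform measure at most $e^{-K_0n}$.
\end{lemma}

\begin{proof}
Expectations refer to the uniform measure on $\cG$. Let $\chi=(1-2\dist(\cdot,\cU)/r)_+$, and extend products with $\chi$ by zero outside $\cU^+$. A tangent vector $B$ is generated by $\Theta=B-B^*$, and $\|\Theta\|\le\|B\|_\HS$. So $\chi u_i$ and $\chi v_i$ are $K2^{j-i}\lambda$-Lipschitz on $\cG$, and $\chi Y$ is $K\lambda$-Lipschitz.

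\smallskip\noindent{\bf Fluctuations.}
For a unit vector $y\in\R^n$, the function $y^T(\chi Y)y$ is $K\sqrt n\,\lambda$-Lipschitz. By (G1), it deviates from its mean by more than $t\lambda$ with probability at most $2e^{-cnt^2}$. Take a union bound over a $\frac14$-net of the sphere with $9^n$ points, and let $t$ be a large constant. This gives $\|\chi Y-\E[\chi Y]\|_\infty\le K\lambda$ outside a set of measure $e^{-K_0n}$.

\smallskip\noindent{\bf The mean.}
Fix a unit vector $w\in H$ and an orthonormal basis $(e_l)$ of $H$, and define $\Theta_lu=\ip wue_l-\ip{e_l}uw$. Since $H$ has codimension at most $2$, any operator $G$ and any $u\in V$ satisfy
\[ \sum_l\ip{e_l}{G\Theta_lu}=\tr(G)\ip wu+O(\|G\|\,\|u\|). \]
The derivative of the Lipschitz function $\chi\ip{e_l}{u_j-v_j}$ along the flow of $\Theta_l$ has mean zero. Sum over $l$. The terms in which $\chi$ is differentiated add up to the derivative of $\chi$ along $\sum_l\ip{e_l}{u_j-v_j}\Theta_l$. This operator has Hilbert--Schmidt norm at most $2\lambda$, so these terms contribute $O(\lambda)$. After division by $N$ we are left with
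\[
 \bigg|\sum_i\E\Big[\tfrac1N\tr(G_iP^\perp)\,\chi\ip w{u_i}-\tfrac1N\tr(G_iP)\,\chi\ip w{v_i}\Big]\bigg|\le\frac{K\lambda}N.
\]
The function $\frac1N\tr(G_iP^\perp)-p_i$, extended by zero outside $\cU^+$, has mean zero and is bounded by $K8^{i-j}$. By (G1), $\chi\ip w{u_i}$ has standard deviation at most $K2^{j-i}\lambda/\sqrt N$. Replacing the trace by $p_i$ thus costs at most $K4^{i-j}\lambda/\sqrt N$, and likewise for $q_i$. Hence $|\ip w{\E[\chi Y]}|\le K\lambda/\sqrt N$.

As $w$ was arbitrary, the component of $\E[\chi Y]$ in $H$ has spectral norm at most $K\lambda\sqrt{n/N}\le K\lambda$. Let $Y_0$ be the component in $H^\perp$, and recall that $\chi=1$ on $\cU$.
\end{proof}

Lemma~\ref{le:deloc} will control a difference $X-\tau S$. To recover $X$ and $S$ from it we have to take a matrix square root, which loses a logarithm. The second bound below is a variant of Kato's estimate for the absolute value~\cite{Kato}.

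\begin{lemma}\label{le:oplip}
Let $\nu>0$ and $f(w)=\sqrt{w^2+\nu}$. For all $W,W'\in V$,
\[ \|f(W)-f(W')\|_\infty\le K\min\big\{\log n,\ \log(2+\|W'\|_\infty/\sqrt\nu)\big\}\,\|W-W'\|_\infty. \]
\end{lemma}

\begin{proof}
A $1$-Lipschitz function acts on symmetric matrices with Lipschitz constant $O(p)$ in the Schatten $p$-norm, $p\ge2$, see~\cite{CMPS}. Taking $p=\log n$ gives the first bound.

For the second, scale to $\nu=1$ and let $M=2\|W'\|_\infty+1$. If $\|W\|_\infty>M$, the left-hand side is at most $\|W\|_\infty+1\le2\|W-W'\|_\infty$. Otherwise put $a=\sqrt{1+t^2}$ and use
\[ f(W)-f(W')=\frac2\pi\int_0^\infty t^2\big((W'^2+a^2)^{-1}-(W^2+a^2)^{-1}\big)\,dt. \]
We have $(W^2+a^2)^{-1}=a^{-1}\operatorname{Im}(W-ia)^{-1}$ and $\|W^2-W'^2\|_\infty\le2M\|W-W'\|_\infty$. By the resolvent identity, the integrand has norm at most $\min\{1/a,2M/a^2\}\,\|W-W'\|_\infty$. Integration gives the claim.
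\end{proof}

\subsection{Estimates along the central path}

The logarithm is compensated by the fact that few eigenvalues of $Z(\mu)$ are close to zero. To quantify this, put $T(\mu)=X(\mu)+S(\mu)=(Z(\mu)^2+4\mu)^{1/2}$ and
\[ \sigma(\mu)=\mu\|T(\mu)^{-1}\|,\qquad \omega(\mu)=\sigma(\mu)/\sqrt\mu\le\tfrac12,\qquad \Lambda(\mu)=\min\{\log n,\log(2/\mu)\}. \]

\begin{lemma}\label{le:path}
\textup{(a)} For $L\in\cU^+$ and $0<\mu\le1$ we have $\sigma(\mu)\ge c\mu$, and the derivatives with respect to $\mu$ satisfy $\|X'\|+\|S'\|+|\sigma'|\le K\sigma/\mu$.

\textup{(b)} For each $\mu\in(0,1)$, with probability at least $1-Ke^{-2n}$, we have $Z(\mu)\in\cH$ and
\begin{equation}\label{eq:good}
\begin{gathered}
 \|X(\mu)-I\|_\infty+\|S(\mu)-I\|_\infty\le K(1-\mu),\qquad \Lambda(\mu)\,\omega(\mu)\le K,\\
 \|Y\|_\infty\le K\|Y\|\quad\text{for all }Y\in\operatorname{span}\{x(\mu),s(\mu)\}.
\end{gathered}
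\end{equation}

\textup{(c)} With probability at least $1-Ke^{-2n}$, we have $\omega(\mu)\le1/n$ for all $\mu\le e^{-10n}$.
\end{lemma}

\begin{proof}
(a) Since $\|T\|\le K$, we have $\|T^{-1}\|\ge c$. The function $g=\partial_\mu\phi_\mu=(z^2+4\mu)^{-1/2}$ takes the value $T^{-1}$ at $Z(\mu)$. Hence $\|\partial_\mu F_\mu\|\le K\|T^{-1}\|$, and the same bound follows for $Z'=-J^{-1}\partial_\mu F_\mu$, $X'$ and $S'$. For $\sigma'$ use $|\partial_zg|\le1/(4\mu)$ and $|\partial_\mu g|\le g/(2\mu)$.

(b) Integrating (a) from $\mu$ to $1$ gives $\|x\|+\|s\|\le K(1-\mu)$ on $\cU^+$. Along the flow of $\Theta$ we have $\dot P=\Theta P-P\Theta$. Differentiating $P^\perp x=0$ and $Ps=0$ therefore gives
\begin{equation}\label{eq:response}
 P^\perp\dot x-P\dot s=P^\perp\Theta x-P\Theta s.
\end{equation}
The left-hand side is $J\dot Z$. So Lemma~\ref{le:deloc} applies on $\Gr$ with $j=1$, $u_1=x$, $v_1=s$, $G_1=J^{-1}$ and $\lambda=K(1-\mu)$. By~\eqref{eq:traces}, $\tau=q_1/p_1$ lies in $[c,K]$. With the required probability we get $\|x-\tau s\|_\infty\le K(1-\mu)$, and so the eigenvalues of $W=X-\tau S$ are $1-\tau+O(1-\mu)$. Since $X=\phi_{\tau\mu}(W)$, $\tau S=X-W$ and $\phi_\tau(1-\tau)=1$, the first bound in~\eqref{eq:good} follows.

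It implies $\|x\|_\infty,\|s\|_\infty\le K(1-\mu)$. Together with Lemma~\ref{le:apriori}(b) and $\ip xs=0$, this gives $Z(\mu)\in\cH$ and the last bound.

The bound on $\Lambda\omega$ is trivial for $\mu>\bar\mu$. Otherwise apply Proposition~\ref{prop:compare}(a) with $\eta=\max\{\mu^{1/4},n^{-1/8}\}$. Except with probability $N^Ke^{-cn^{3/2}}$ we get $\omega^2\le K\eta+\mu/\eta^2\le K\eta$, and $\Lambda\sqrt\eta$ is bounded.

(c) By Proposition~\ref{prop:compare}(a), except with probability $e^{-2n}$, all eigenvalues of $Z(e^{-10n})$ have modulus above $e^{-3n}$. For $L\in\cU$ and $\mu\le e^{-10n}$, part (a) gives $\|Z(\mu)-Z(e^{-10n})\|_\infty\le K\sqrt n\,e^{-5n}$. So $\omega(\mu)\le2e^{3n}\sqrt\mu\le1/n$.
\end{proof}

\subsection{A truncated Newton iteration}

Write $\theta=\beta^2$. From now on $\beta$ is a sufficiently small constant, and $c$ and $K$ do not depend on it.

Put $Z_i=X_i-S_i$, $T_i=X_i+S_i$, $x_i=X_i-\hat X_{\mu_i}$ and $s_i=S_i-\hat S_{\mu_i}$. The first two equations in~\eqref{eq:path} are linear, and the third is the quadratic equation $T^2-Z^2=4\mu$. After $y_i$ is eliminated, the $i$-th Newton system is therefore equivalent to
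\begin{equation}\label{eq:newton}
 x_i\in L,\qquad s_i\in L^\perp,\qquad T_i^2-Z_i^2=4\mu_i+(T_i-T_{i-1})^2-(Z_i-Z_{i-1})^2.
\end{equation}
We truncate the last two terms, so that the iteration is defined on all of $\cU^+$. Fix a smooth function $\psi\colon\R\to[0,2]$ with bounded derivative and $\psi(t)=t^2$ for $|t|\le1$, and let $\psi_i(t)=\theta\mu_i\,\psi\big(t/(\beta\sqrt{\mu_i})\big)$. The \emph{truncated iteration} starts at $X_0=S_0=I$ and is given by
\begin{equation}\label{eq:trunc}
\begin{gathered}
 x_i\in L,\qquad s_i\in L^\perp,\qquad T_i=(Z_i^2+4\mu_i+Q_i)^{1/2},\\
 Q_i=\psi_i(T_i-T_{i-1})-\psi_i(Z_i-Z_{i-1}).
\end{gathered}
\end{equation}

\begin{lemma}\label{le:trunc}
For $L\in\cU^+$ the equations~\eqref{eq:trunc} can be solved successively. The solutions $(X_i,S_i)$ are isolated, positive definite and smooth in $L$, and
\begin{equation}\label{eq:close}
 \|X_i-X(\mu_i)\|+\|S_i-S(\mu_i)\|\le K\theta\,\sigma(\mu_i).
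\end{equation}
Let $J_i$ be the derivative of $F_{\mu_i}$ at $Z_i$. For skew-adjoint $\Theta$ and $f_i=P^\perp\Theta x_i-P\Theta s_i$,
\begin{equation}\label{eq:memory}
 \|\dot X_j\|+\|\dot S_j\|\le K\sum_{i=1}^j8^{i-j}\|f_i\|,\qquad \dot Z_j=J_j^{-1}f_j+\sum_{i=1}^j\Gamma_{ji}f_i.
\end{equation}
The operators $\Gamma_{ji}$ are smooth in $L$, do not depend on $\Theta$, and satisfy
\[ \|\Gamma_{ji}\|\le K\beta\,8^{i-j},\qquad \|\Gamma_{ji}\|_\HS\le K\beta\,8^{i-j}\,\omega(\mu_j)\sqrt N. \]
\end{lemma}

\begin{proof}
Let $\mu=\mu_i$. Regard $Q=Q_i$ and
\[ U=(Z_i^2+4\mu)^{1/2},\qquad \tilde U=(Z_i^2+4\mu+Q)^{1/2},\qquad \Psi=\tfrac12(\tilde U-U) \]
as functions of four free matrices $Z_i,T_i,Z_{i-1},T_{i-1}$. We have $\|Q\|_\infty\le2\theta\mu$, so $\tilde U^2\succeq U^2/2\succeq2\mu I$. The identity $\tilde U\Psi+\Psi U=Q/2$ has the solution $\Psi=\frac12\int_0^\infty e^{-t\tilde U}Qe^{-tU}dt$. It can also be solved entry by entry in the eigenbases of $\tilde U$ and $U$. These two forms give
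\begin{equation}\label{eq:sylv}
 \|\Psi\|_\infty\le\frac{\|Q\|_\infty}{2\sqrt\mu}\le\theta\sqrt\mu,\qquad \|\Psi\|\le\tfrac12\|QU^{-1}\|\le\theta\mu\|U^{-1}\|.
\end{equation}
Write $\cL_AY=AY+YA$. Differentiating $\tilde U^2-U^2=Q$ gives $\cL_{\tilde U}\,d\Psi=\frac12dQ-\cL_\Psi\,dU$. By~\eqref{eq:divdiff}, $\|dU\|\le1$ and $\|dQ\|\le K\beta\sqrt\mu$. Hence
\begin{equation}\label{eq:factor}
 d\Psi=\cK_i\cM_i,\qquad \cK_i=\sqrt\mu\,\cL_{\tilde U}^{-1},\qquad \|\cM_i\|\le K\beta.
\end{equation}
The eigenvalues of $\cL_{\tilde U}$ are the pairwise sums of those of $\tilde U$, so $\|\cK_i\|\le1$ and $\|\cK_i\|_\HS\le K\sqrt{\mu N}\,\|U^{-1}\|$.

Substitute $X_i=\phi_\mu(Z_i)+e_i$ and $S_i=\phi_\mu(-Z_i)+e_i$, so that $T_i=U+2e_i$. Then~\eqref{eq:trunc} becomes
\[ F_\mu(Z_i)=Re_i,\qquad e_i=\Psi. \]
By Proposition~\ref{prop:regular}, $F_\mu$ has a smooth $K$-Lipschitz inverse on a ball of radius $c$ around $0$. On this ball the first equation determines $Z_i$ from $e_i$. The resulting map $e_i\mapsto\Psi$ is $K\beta$-Lipschitz and has values of norm at most $\theta$. So it has a unique fixed point, which is smooth in $L$ by the implicit function theorem. Operator monotonicity of the square root gives $T_i\succeq(Z_i^2+2\mu)^{1/2}\succ\pm Z_i$, that is, $X_i,S_i\succ0$.

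By~\eqref{eq:sylv}, $\|Z_i-Z(\mu)\|\le K\|e_i\|\le K\theta\mu\|U^{-1}\|$. As $(z^2+4\mu)^{-1/2}$ is $1/(4\mu)$-Lipschitz, this implies $\|U^{-1}\|\le\|T(\mu)^{-1}\|+K\theta\|U^{-1}\|$. Hence $\mu\|U^{-1}\|\le2\sigma(\mu)$. This proves~\eqref{eq:close}, and also $\|\cK_i\|_\HS\le K\omega(\mu_i)\sqrt N$.

Finally, differentiating as in~\eqref{eq:response} gives the linear system
\[
 J_i\dot Z_i=f_i+R\dot e_i,\qquad \dot T_i=dU(\dot Z_i)+2\dot e_i,\qquad \dot e_i=\cK_i\cM_i(\dot Z_i,\dot T_i,\dot Z_{i-1},\dot T_{i-1}),
\]
with $\dot Z_0=\dot T_0=0$. For arbitrary right-hand sides $f_i$, the numbers $a_i=\|\dot Z_i\|+\|\dot T_i\|$ satisfy $a_i\le K\|f_i\|+K\beta(a_i+a_{i-1})$, and so $a_i\le K\|f_i\|+a_{i-1}/8$. Thus the system has a unique solution, which is linear in the $f_i$ and obeys the first bound in~\eqref{eq:memory}. Inserting this solution into
\[ \dot Z_j=J_j^{-1}f_j+J_j^{-1}R\,\cK_j\cM_j(\dot Z_j,\dot T_j,\dot Z_{j-1},\dot T_{j-1}) \]
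defines the $\Gamma_{ji}$. Their bounds follow from those for $\cK_j$ and $\cM_j$.
\end{proof}

\subsection{Weak average-case analysis of the interior-point method}

\begin{proof}[Proof of Theorem~\ref{thm:ipm}]
Let $(X_i,S_i)$ be the truncated iteration. We show that, with probability at least $1-e^{-n}$, we have $L\in\cU$ and
\begin{equation}\label{eq:goal}
 \|X_k-X_{k-1}\|_\infty+\|S_k-S_{k-1}\|_\infty<\beta\sqrt{\mu_k}\qquad\text{for all }k\ge1.
\end{equation}
Fix $k$ and put $\mu=\mu_k$. Let $\bar X,\bar S,\bar x,\bar s,\sigma,\omega,\Lambda$ denote the values on the central path at $\mu$. For $0\le i\le k$ let
\[ \ell_i=\|X_i-\bar X\|_\infty+\|S_i-\bar S\|_\infty. \]
By Lemma~\ref{le:path}(a), $\sigma(\mu')\le(\mu'/\mu)^K\sigma$ for $\mu'\ge\mu$. Also $\log(\mu_i/\mu)\le2\theta(k-i)$ and $\mu\le K\sigma$. Integrating $X'$ and $S'$ and using~\eqref{eq:close}, we obtain on $\cU^+$
\begin{equation}\label{eq:L2}
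 \|X_i-\bar X\|+\|S_i-\bar S\|+(\mu_i-\mu)\le K2^{k-i}\theta\sigma.
\end{equation}

\smallskip\noindent{\bf Conditioning on the central point.}
Let $j\in\{k-1,k\}$, $j\ge1$. Consider a fibre for the parameter $\mu$ whose base point satisfies~\eqref{eq:good}. On it $\bar x$, $\bar s$, $\sigma$ and $\omega$ are constant. Put $u_i=x_i-\bar x$ and $v_i=s_i-\bar s$. The operators $\Theta$ in Lemma~\ref{le:deloc} annihilate $\bar x$ and $\bar s$, so $f_i=P^\perp\Theta u_i-P\Theta v_i$. By~\eqref{eq:memory} and~\eqref{eq:L2}, that lemma applies with
\[ \lambda=K\theta\sigma,\qquad G_j=J_j^{-1}+\Gamma_{jj},\qquad G_i=\Gamma_{ji}\quad(i<j). \]
From~\eqref{eq:traces} we get $p_j,q_j\in[\alpha/2,K]$. The Hilbert--Schmidt bound for $\Gamma_{ji}$ and $\omega(\mu_j)\le K\omega$ give $|p_i|,|q_i|\le K\beta\omega\,8^{i-j}$ for $i<j$. By~\eqref{eq:good}, $\|Y_0\|_\infty\le K\theta\sigma$. Finally, $u_i$ and $v_i$ differ from $X_i-\bar X$ and $S_i-\bar S$ by at most $\kappa(\mu_i-\mu)$ in the spectral norm.

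Put $\tau=q_j/p_j$ and recall that $\sigma=\omega\sqrt\mu$. We conclude that for all $L\in\cU$ in the fibre, outside a set of measure $e^{-K_0n}$, there is $\tau\in[c,K]$ such that $W_j=X_j-\tau S_j$ and $\bar W=\bar X-\tau\bar S$ satisfy
\begin{equation}\label{eq:W}
 \|W_j-\bar W\|_\infty\le K\omega\Big(\theta\sqrt\mu+\beta\sum_{1\le i<j}8^{i-j}\ell_i\Big).
\end{equation}
By Lemmas~\ref{le:transfer} and~\ref{le:path}(b), with probability at least $1-Ke^{-2n}$ we have $L\in\cU$, \eqref{eq:good}, and~\eqref{eq:W} for the admissible values of $j$.

\smallskip\noindent{\bf Recovering the primal and dual parts.}
Assume that this event occurs. The positive definite matrices $X_j+\tau S_j$ and $\bar X+\tau\bar S$ satisfy
\[ (X_j+\tau S_j)^2=W_j^2+4\tau\mu_j+\tau Q_j,\qquad (\bar X+\tau\bar S)^2=\bar W^2+4\tau\mu. \]
As in~\eqref{eq:sylv}, the first of them is within $K\theta\sqrt\mu$ of $(W_j^2+4\tau\mu)^{1/2}$ in the spectral norm. Since $\|\bar W\|_\infty\le K$, Lemma~\ref{le:oplip} gives $\ell_j\le K\theta\sqrt\mu+K\Lambda\|W_j-\bar W\|_\infty$. Now $\Lambda\omega\le K$, so~\eqref{eq:W} yields
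\begin{equation}\label{eq:recursion}
 \ell_j\le K\theta\sqrt\mu+K\beta\sum_{1\le i<j}8^{i-j}\ell_i,\qquad j\in\{k-1,k\}.
\end{equation}
For $k=1$ and $j=0$ this also holds, by the first bound in~\eqref{eq:good}.

\smallskip\noindent{\bf Induction.}
There are at most $10n/\theta$ indices $k$ with $\mu_k>e^{-10n}$. So for large $n$, with probability at least $1-e^{-n}$, we have $L\in\cU$, the inequalities~\eqref{eq:recursion} for all these $k$, and the conclusion of Lemma~\ref{le:path}(c).

Let $k$ be such an index, and suppose that~\eqref{eq:goal} holds for all smaller indices. Then $\ell_i\le\ell_{k-1}+2^{k-i}\beta\sqrt\mu$ for $i<k$. Since $\theta=\beta^2$, \eqref{eq:recursion} becomes
\[ \ell_j\le K\beta^2\sqrt\mu+K\beta\,\ell_{k-1},\qquad j\in\{k-1,k\}. \]
Taking first $j=k-1$ and then $j=k$, we get $\ell_{k-1}+\ell_k\le K\beta^2\sqrt\mu$. For $\mu_k\le e^{-10n}$ the same bound follows directly from~\eqref{eq:L2}, because $\sqrt n\,\sigma\le\sqrt\mu$. With $\beta$ fixed so small that $K\beta<1$, this proves~\eqref{eq:goal}.

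\smallskip\noindent{\bf Removing the truncation.}
By~\eqref{eq:goal}, $\psi_k$ acts as the square in~\eqref{eq:trunc}, so $(X_k,S_k)$ solves the Newton system~\eqref{eq:newton}. If this square linear system were singular, it would have a line of solutions. The inequality~\eqref{eq:goal} is strict, so the points of the line near $(X_k,S_k)$ would solve~\eqref{eq:trunc}, contrary to Lemma~\ref{le:trunc}. Hence the truncated iteration is the interior-point method.

Finally, $X_kS_k+S_kX_k-2\mu_kI=Q_k/2$ has spectral norm at most $\theta\mu_k$. Summing~\eqref{eq:goal} shows that the iterates converge, with error at most $2\sqrt{\mu_k}/\beta$ in the spectral norm. The limit is feasible and complementary, so it is $(X^*,S^*)$.
\end{proof}

\begin{remark}
The semidefinite cone enters the proof in two essential places. The pairs of eigenvalues of opposite sign in~\eqref{eq:count} provide the margin that makes the problem well conditioned. And in Lemma~\ref{le:deloc}, the spectral norm is tested on a net of size $e^{O(n)}$ while concentration takes place at rate $N\asymp n^2$, so that the exceptional set is exponentially small and no factor $\log n$ is lost.
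\end{remark}

\end{document}
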